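# Convex billiards with few periodic trajectories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the topological lower bounds on the number of periodic trajectories of multidimensional convex billiards are essentially exact. For every $m\ge3$ and every odd prime $p$ we construct a smooth strictly convex billiard in $\mathbf R^{m+1}$ with exactly $m(p-1)$ trajectories of period $p$. This exceeds Karasev's lower bound by $p-3$, whatever the dimension. In particular, the least possible number of 3-periodic trajectories is $2m$. We also show that the Farber–Tabachnikov bound for generic billiards is optimal, for prime periods, up to a factor logarithmic in the dimension.

## 1. Introduction

Consider the billiard inside a closed smooth hypersurface $X\subset\mathbf R^{m+1}$ which is strictly convex, meaning that its second fundamental form is definite. Its $n$-periodic trajectories are the critical points of the perimeter on the space of inscribed $n$-gons with distinct consecutive vertices. The dihedral group $D_n$ acts by relabeling the vertices, and by the *number of trajectories* we always mean the number of $D_n$-orbits. Let $N(m,n)$ be the least number of $n$-periodic trajectories that such a hypersurface can have.

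G. D. Birkhoff [Bi] proved that a plane convex billiard has at least $\varphi(n)$ trajectories of minimal period $n\ge3$, where $\varphi$ is Euler's function. Kuiper's theorem on double normals [Ku] gives $N(m,2)=m+1$. The study of the case $m>1$, $n>2$ was begun by Babenko [Ba]. For $m\ge3$ and odd $n$, Farber and Tabachnikov [FT] showed that $N(m,n)\ge[\log_2(n-1)]+m$, and that a generic $X$ has at least $m(n-1)$ trajectories. For an odd prime $p$, Farber [F] obtained bounds on $N(m,p)$ which are linear in $p$, and Karasev [Ka] improved them to
$$N(m,p)\ \ge\ (m-1)(p-1)+2,\qquad m\ge2. \tag{1.1}$$

These are all lower bounds, and it has been unclear how far they are from the truth (compare [BHTZ, §1.3] for Finsler billiards). The ellipsoid, which is extremal for $n=2$, leaves a large gap. A nearly round ellipsoid with distinct axes has $(p-1)/2$ circles of $p$-periodic trajectories in each coordinate plane. Its small perturbations therefore have at least $\binom{m+1}{2}(p-1)$ trajectories, a number quadratic in the dimension. We know of no better example in the literature.

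The purpose of this paper is to show that the topological bounds give the right answer.

**Theorem 1.** *Let $m\ge3$, and let $n\ge3$ be odd.*

*(I) There are smooth strictly convex hypersurfaces $X\subset\mathbf R^{m+1}$, arbitrarily $C^\infty$-close to the unit sphere, with exactly $m\,\varphi(n)$ billiard trajectories of minimal period $n$.*

*(II) No smooth hypersurface sufficiently $C^2$-close to the unit sphere has fewer.*

Statement (I) is the main result, and (II) follows quickly from known facts. Combining (I) with (1.1) we obtain:

**Corollary 2.** *For every $m\ge3$ and every odd prime $p$,*
$$m(p-1)-(p-3)\ \le\ N(m,p)\ \le\ m(p-1).$$
*In particular $N(m,3)=2m$, and $N(m,p)/(m(p-1))\to1$ as $m\to\infty$, uniformly in $p$.*

Most trajectories in these examples are degenerate. The next theorem concerns generic billiards, that is, those whose $p$-periodic trajectories are Morse critical points of the perimeter.

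**Theorem 3.** *For every $m\ge 1$ and every odd prime $p$ there is a generic smooth strictly convex hypersurface in $\mathbf R^{m+1}$ with at most $(m+1)\lceil\log_2(m+1)\rceil\,(p-1)$ trajectories of period $p$.*

We do not close the gap $p-3$ in Corollary 2 for $p\ge5$. By statement (II), a better example cannot be a small perturbation of the sphere. Our proof of Theorem 1 does not cover $m=2$ or even $n$.

Perturbations of the round sphere were used by Duzhin [D] for submanifolds of Euclidean space and by Tabachnikov [Tab] for dual billiards. For a convex hypersurface they lead to functions of a very special form on a manifold of dimension $2m-1$. Each is determined by one function of $m$ variables, so critical points cannot be rearranged freely.

The proof of Theorem 1 has three parts. In §3 we find an explicit self-indexing Morse function of this special form. In §§4–5 we merge its critical points on each level without leaving the special class. For unrestricted functions, merging critical points along an arc is an idea of Takens [Tak]. The merged points are unstable, and in §6 we make them survive in the actual billiard for all rotation numbers at once.

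## 2. Billiards close to the round sphere

Throughout, $n\ge3$ is odd. In §§3–6 we assume $m\ge3$.

Let $W$ be the $(2m-1)$-dimensional manifold of orthonormal pairs $z=(u,v)$ in $\mathbf R^{m+1}$. We view $z$ as the regular $n$-gon with vertices
$$x_r(z)=u\cos\frac{2\pi r}{n}+v\sin\frac{2\pi r}{n}\in S^m,\qquad r\in\mathbf Z_n,$$
and call the points of $W$ *polygons*. The group $D_n$ acts freely on $W$. Let $\tau_r$ be the unit tangent vector of the circumscribed great circle at $x_r$, pointing towards $x_{r+1}$. For a function $f$ on $S^m$ put
$$Rf=\sum_r f\circ x_r:\ W\to\mathbf R .$$

Let $X_\rho=\{(1+\rho(x))x:\ x\in S^m\}$, and let $K$ be the set of the $\varphi(n)/2$ integers $0<k<n/2$ prime to $n$. For $k\in K$, points $y_r\in S^m$ and numbers $\rho_r$, set
$$L_k=\frac1{2\sin(\pi k/n)}\sum_r\big|(1+\rho_{r+k})y_{r+k}-(1+\rho_r)y_r\big| .$$
With $\rho_r=\rho(y_r)$, the critical points of $L_k$ are the trajectories in $X_\rho$ which visit the points over $y_0,y_k,y_{2k},\dots$ in this order. When $y_r=x_r(z)$ and all $\rho_r=0$ we have
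$$L_k=n,\qquad \partial L_k/\partial\rho_r=1. \tag{2.1}$$
If $x_r$ is displaced by $\mu_r\tau_r+\nu_r$, with $\nu_r\perp u,v$, the second order term of $L_k$ is
$$-\frac18\sum_r(\mu_{r+k}-\mu_r)^2+\frac1{4\sin^2(\pi k/n)}\sum_r\Big(\cos\frac{2\pi k}{n}\,|\nu_r|^2-\langle\nu_r,\nu_{r+k}\rangle\Big). \tag{2.2}$$
Fourier expansion in $r$ shows that the kernel of this form is $T_zW$.

**Proposition 4.** *If $\rho$ is smooth and $C^2$-small, there are smooth $D_n$-invariant functions $\Phi_k^\rho$ on $W$, $k\in K$, whose critical orbits correspond bijectively to the trajectories of minimal period $n$ in $X_\rho$. The correspondence preserves nondegeneracy. For a smooth family $f_\epsilon$ one has $\Phi_k^{\epsilon f_\epsilon}=n+\epsilon Rf_0+O(\epsilon^2)$ in $C^\infty$.*

*Proof.* We may assume that the principal curvatures of $X_\rho$ lie in $[1/2,2]$. A chord meeting $X_\rho$ at an angle $\vartheta$ then has length between $\sin\vartheta$ and $4\sin\vartheta$. If one chord of an $n$-periodic trajectory were very short, all its chords and angles would be small. Its total turning would then be less than $2\pi$, which is impossible. Hence, as $\rho\to0$, the $n$-periodic trajectories approach those of $S^m$.

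A trajectory in $S^m$ advances along a great circle by a constant angle $2\pi k/n$, where $0<k<n/2$. For each $k$ these trajectories form a critical manifold of the perimeter which is nondegenerate in the sense of Bott ([Ba, Proposition 3.1], see also [F, §6]). Take an invariant tubular neighborhood of it. For small $\rho$ the perimeter has a unique critical point on each normal disc. Its values at these points define a smooth function on the manifold, with the same critical points as the perimeter.

If $e=\gcd(k,n)>1$, the cyclic shift by $n/e$ preserves each normal disc and so fixes its critical point. The resulting trajectories are iterated. If $k\in K$, we label the vertices as in $L_k$. The manifold becomes $W$ and we obtain $\Phi_k^\rho$. The expansion follows from (2.1). $\square$

We will need some properties of the vertex maps. Since $n$ is odd, no two vertices are antipodal, so *two polygons with two common vertices lie in the same $D_n$-orbit*. Put
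$$V_r=\ker dx_r\subset TW,\qquad E_r=x_r^*T^*S^m\subset T^*W,\qquad \omega=\langle du,v\rangle=\langle dx_r,\tau_r\rangle .$$
Here $\omega$ is the standard contact form, $V_r$ has rank $m-1$, and $E_r$ is the annihilator of $V_r$. For $r\ne r'$ the map $(x_r,x_{r'})$ is an embedding, and
$$E_r+E_{r'}=T^*W,\qquad E_r\cap E_{r'}=\mathbf R\omega,\qquad dx_{r'}(V_r)=\{u,v\}^\perp. \tag{2.3}$$

A critical point $z$ of $F=Rf$ is called *split* if the Hessian of $F$ is nondegenerate on $V_0$. Then for $x$ near $x_0(z)$ the restriction of $F$ to $x_0^{-1}(x)$ has a unique critical point $z(x)$ near $z$. We call $h(x)=F(z(x))$ the *reduced function*. Its critical points correspond to those of $F$ near $z$. Adding to $f$ a function $g$ supported near $x_0(z)$ replaces $h$ by $h+g$.

## 3. A self-indexing function

**Proposition 5.** *There is a smooth function $f$ on $S^m$ such that $F=Rf$ is a Morse function with the following properties.*

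*(i) Critical points of index $\kappa$ have value $\kappa+3$, and every index $0\le\kappa\le 2m-1$ occurs. There is one critical orbit for each of $\kappa=0,\,2m-1$, and there are two for each of $\kappa=1,\,2m-2$.*

*(ii) The spherical distance between vertices of critical polygons from different orbits is never an integer multiple of $2\pi/n$.*

*Proof.* Let $d=m+1$ and $A_-=\operatorname{diag}(1,2,\dots,d)$. Choose $\xi\in\mathbf R^d$ with
$$\xi_j^2=\frac12\prod_{i\ne j}\frac{j-i-\frac12}{j-i}>0,$$
and put $A_+=A_-+\xi\xi^T$. Comparing residues gives
$$\frac{\det(t-A_+)}{\det(t-A_-)}=1-\sum_j\frac{\xi_j^2}{t-j}=\prod_j\frac{t-j-\frac12}{t-j}.$$
Thus $A_+$ has eigenvalues $j+\frac12$. Let $A=\frac12(A_-+A_+)$. No eigenvector of $A_-$, $A$ or $A_+$ is orthogonal to $\xi$, since it would be an eigenvector of $A_-$, while all $\xi_j\neq0$.

Set $b=\frac12(\sec(\pi/n)-1)$ and consider the piecewise quadratic $C^1$ function
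$$f(x)=\frac2n\langle Ax,x\rangle+\frac1{2b}\,\langle\xi,x\rangle\,|\langle\xi,x\rangle| . \tag{3.1}$$
Let $P$ be the plane of the polygon $z=(u,v)$, and write $Z=\langle\xi,u\rangle+i\langle\xi,v\rangle=|Z|e^{i\theta}$. For a symmetric matrix $B$ put $\operatorname{tr}_PB=\langle Bu,u\rangle+\langle Bv,v\rangle$, so that $|Z|^2=\operatorname{tr}_P\xi\xi^T$. Then
$$F=\operatorname{tr}_PA+\frac{\beta(\theta)}{2b}|Z|^2,\qquad \beta(\theta)=\sum_r\cos\Big(\theta-\frac{2\pi r}n\Big)\Big|\cos\Big(\theta-\frac{2\pi r}n\Big)\Big| .$$
Since $n$ is odd, $\beta(\theta+\pi/n)=-\beta(\theta)$. For $|\theta|\le\pi/(2n)$ we have
$$\beta(\theta)=\sum_{|j|<n/2}(-1)^j\cos^2\Big(\theta-\frac{\pi j}n\Big)=\frac{(-1)^{(n-1)/2}}2\Big(1-\frac{\cos2\theta}{\cos(\pi/n)}\Big).$$
So in each period $2\pi/n$ the function $\beta$ has exactly two critical points. They are nondegenerate, with values $\pm b$.

Where $Z=0$ we have $dF=d\operatorname{tr}_PA$. This vanishes only if $P$ is $A$-invariant, which is impossible for $P\perp\xi$.

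Where $Z\ne0$ we use $(P,\theta)$ as local coordinates. At a critical point $\beta(\theta)=\pm b$, and nearby
$$F=\operatorname{tr}_PA_\pm+\frac{\beta(\theta)\mp b}{2b}|Z|^2 .$$
The function $\operatorname{tr}_PA_\pm$ is a Morse function on the Grassmannian. Its critical points are the planes $P_{ij}^\pm$ spanned by the $i$-th and $j$-th eigenvectors, $i<j$, and their indices are $i+j-3$. Each such plane carries one critical orbit of $F$, which is nondegenerate:

- the orbit in $P_{ij}^-$ has index $i+j-3$ and value $i+j$;
- the orbit in $P_{ij}^+$ has index $i+j-2$ and value $i+j+1$.

This proves (i). No vertex of a critical polygon lies on $\xi^\perp$. Hence we can make $f$ smooth by a $C^1$-small change near $\xi^\perp$ without affecting the critical points.

For (ii) we first show that each critical polygon has two vertices belonging to no other critical orbit. Two of the planes with the same sign can meet only in an eigenline. A polygon has at most one vertex on the two orthogonal eigenlines in its plane, because $n$ is odd. Planes of opposite signs meet only at $0$. Indeed, a nonzero vector of $P^+_{ij}$ has coordinates
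$$\xi_l\Big(\frac{c}{l-i-1/2}+\frac{c'}{l-j-1/2}\Big),\qquad l=1,\dots,d,$$
of which at most one vanishes, whereas a vector in a coordinate plane has at least $d-2\ge2$ zero coordinates.

By (2.3), a $C^2$-small change of $f$ near these two vertices moves the critical polygon to any prescribed nearby position and keeps its value. The other critical orbits are unaffected. Moving the orbits one at a time into general position gives (ii). $\square$

## 4. Arcs through the critical points

The constructions of this section and the next are made for all $\kappa=1,\dots,2m-2$ simultaneously, and we omit $\kappa$ from the notation.

If $2\le\kappa\le2m-3$, the regular part of the level $\{F=\kappa+3\}$ is connected, because the gradient lines which miss it fill finitely many discs of codimension at least two in $W$. If $\kappa=1$ or $2m-2$, its image in $W/D_n$ is a punctured sphere, which is also connected. So in all cases we can choose a component $\Sigma$ of the regular part, and representatives $z_1,\dots,z_q$ of all critical orbits of index $\kappa$ in the closure of $\Sigma$. If $q>2$, then $\Sigma$ is the whole regular part.

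In this section $F$ is deformed only through Morse functions with fixed critical points and values. Such a deformation is induced by an isotopy of $W$, so these choices persist.

Fix an integer $\iota$ with $0\le\iota\le m-1$ and $1\le\kappa-\iota\le m-1$.

**Lemma 6.** *One can deform $f$ so that each $z_j$ is split, the Hessian of $F$ has index $\iota$ on $V_0$, and the Hessian $S$ of the reduced function is nondegenerate and indefinite on the hyperplane $\tau_0^\perp\subset T_{x_0}S^m$.*

*Proof.* Let $H$ be the Hessian at $z_j$. Add to $f$ a small quadratic form $T$ centered at a vertex $x_r(z_j)$ and cut off at radius $\delta$. This perturbation has $C^2$-norm $O(|T|)$ and $C^1$-norm $O(\delta)$. For small $\delta$ it creates no critical points, and it replaces $H$ by $H+x_r^*T$. The admissible size of $T$ depends only on $\|H^{-1}\|$. In finitely many steps we can therefore follow any path of nondegenerate forms $H+\sum x_r^*T_r$.

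Write $T_{z_j}W=V'\oplus V_0$ with $V'\supset V_1$, and correspondingly
$$H=\begin{pmatrix}A&B\\B^T&C\end{pmatrix}.$$
Using $x_0$ and $x_1$ we can vary $A$ and $C$ arbitrarily with $B$ fixed. By (2.3), adding a small generic multiple of $x_2^*|\cdot|^2$ makes $B$ injective and $C$ nondegenerate. Then $S=A-BC^{-1}B^T$ and $\operatorname{ind}S+\operatorname{ind}C=\kappa$. By varying $A$ we can deform $S$ to any nondegenerate form of the same index.

Suppose that $\operatorname{ind}C<\iota$. Then $C$ has a positive direction and $S$ has a negative one. Choose bases in which $B=\binom I0$ and $C$ is diagonal with $c_{11}>0$. Deform $S$ to a diagonal form with $s_{11}<0$. Now $H$ has the direct summand
$$\begin{pmatrix}a_{11}&1\\1&c_{11}\end{pmatrix},\qquad a_{11}c_{11}<1.$$
Multiply its diagonal entries by a parameter running from $1$ to $-1$. The summand stays nondegenerate, and $\operatorname{ind}C$ increases by one. The case $\operatorname{ind}C>\iota$ is symmetric.

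Thus we reach $\operatorname{ind}C=\iota$, and then $S$ is indefinite. Since $\dim\tau_0^\perp\ge2$, a last deformation of $S$ gives the remaining property. $\square$

**Proposition 7.** *After a further deformation of $f$ there are smooth arcs $\gamma:J\to W$, one for each $\kappa$, and interior points $t_1<\dots<t_q$ of the compact interval $J$, with the following properties.*

*(a) $\gamma(t_j)=z_j$, the function $F\circ\gamma$ is constant, and $\omega(\gamma')>0$.*

*(b) Along $\gamma$ we have $dF\notin E_1$ except at the $t_j$. There is a union $J_0$ of closed intervals around the $t_j$, containing the ends of $J$, on which $dF\in E_0$ and the Hessian of $F$ along the fiber of $x_0$ is nondegenerate of index $\iota$.*

*Let $\Gamma$ be the union of all the arcs, one minimum and one maximum of $F$. Let $\Delta=\bigcup_rx_r(\Gamma)\subset S^m$.*

*(c) The curves $x_r\circ\gamma$, for all $r$ and $\kappa$, are embedded and mutually disjoint, and they miss the vertices of the minimum and the maximum.*

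*(d) A polygon outside $D_n\Gamma$ has at most two vertices in $\Delta$. If it has two, then at one of them $\Delta$ is a curve not orthogonal to the great circle of the polygon.*

*Proof.* By Proposition 5(ii), a noncritical polygon has at most one vertex among the vertices of critical polygons. So, by (2.3), adding to $f$ functions which are flat at the critical vertices varies the 1-jet of $F$ freely at every noncritical polygon. By transversality we may assume that
$$\Lambda=\{z\in\Sigma:\ dF\in E_r\text{ for some }r\}$$
is a finite union of submanifolds of codimension $m-1\ge2$ in $\Sigma$. Outside $\Lambda$ all the maps $x_r|_\Sigma$ are submersions.

*The arc near $z_j$.* Let $w\in\tau_0^\perp$ be a nonzero null vector of $S$. By Lemma 6, null vectors with either sign of $\langle\cdot,\tau_0\rangle$ occur arbitrarily close to $w$ and to $-w$. Each is tangent to a curve in the level set of $h$, and this curve lifts by $x\mapsto z(x)$ to a curve along which $dF\in E_0$.

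The punctured null cone of $H$ is connected or has two components exchanged by $-1$. We can therefore choose a short piece of such a curve through each $z_j$, with $\omega(\gamma')>0$, so that it leaves $z_j$ into $\Sigma$ if $j<q$ and arrives from $\Sigma$ if $j>1$. These pieces form $\gamma|_{J_0}$. Call their points, together with the chosen minimum and maximum, *fixed*.

If the pieces are short, the distance between vertices of two different fixed points is never a multiple of $2\pi/n$. Near different critical points this follows from Proposition 5(ii). On a single piece, the distance between $x_r\gamma(t)$ and $x_{r'}\gamma(t')$ is such a multiple at $t'=t$. It leaves that value with nonzero speed because $\omega(\gamma')\ne0$.

*Joining the pieces.* The open set $\Sigma'$ where $\omega|_\Sigma\ne0$ contains $\Sigma\setminus\Lambda$, so it is connected. The form $d\omega$ is symplectic on $\ker\omega$, which has dimension at least four, so it does not vanish on any hyperplane of $\ker\omega$. Hence the distribution $\ker\omega|_{\Sigma'}$ is bracket generating.

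By the Chow–Rashevskii theorem, any two points of $\Sigma'$ are joined by a chain of integral curves of vector fields tangent to this distribution. Add to these fields a small multiple of a field on which $\omega=1$. We see that the open set of points reachable from a given point by curves with $\omega(\gamma')>0$ is dense. The same holds backwards in time, so any two points are joined by such a curve. We connect consecutive pieces in this way and round the corners.

*General position.* Perturb $\gamma$ within $\Sigma$ on the open set $J\setminus J_0$, in the strong topology. First make it avoid $\Lambda$ there. This gives (b), since on $J_0$ the condition $dF\in E_1$ would make $dF$ a multiple of $\omega$, and hence zero.

Next consider vertices belonging to two or three distinct parameter values, at most one of them fixed. We impose transversality to the following submanifolds of $(S^m)^2$ and $(S^m)^3$:

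- the diagonal, of codimension $m>2$;
- the pairs of distinct vertices of a polygon, of codimension one;
- the triples of distinct vertices of a polygon, of codimension $m+1>3$.

Each projects submersively to every factor, so the multijet transversality theorem applies although one point may be fixed. The first condition gives (c). The vertices in $\Delta$ of a polygon outside $D_n\Gamma$ belong to distinct parameter values, at most one of them fixed. Hence the other two conditions give (d). $\square$

## 5. Merging the critical points

A change of $f$ near $\Delta$ affects every polygon with a vertex there. The following lemma controls the polygons far from $\Gamma$.

**Lemma 8.** *Let $F=Rf$ be a Morse function whose critical points lie in $D_n\Gamma$. Let $\xi$ be a smooth field of covectors along $\Delta$, conormal to its curves and zero at its isolated points. After adding to $f$ a small function which is flat on $\Delta$, the following holds.*

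*For every neighborhood $U$ of $\Gamma$ and every $M>0$, all critical points of $R(f+g)$ lie in $D_nU$, provided the graph of $dg$ lies in a sufficiently small neighborhood of*
$$(\text{zero section})\ \cup\ \{\lambda\,\xi(x):\ x\in\Delta,\ |\lambda|\le M\}.$$

*Proof.* Small functions which are flat on $\Delta$ do not change the critical set of $F$. For a polygon $z\notin D_n\Gamma$, let $T_z\subset T_zW$ be the common kernel of the covectors $x_r^*\xi$, taken over the vertices of $z$ in $\Delta$. By compactness it suffices to achieve $dF|_{T_z}\ne0$ for all such $z$. This is automatic when all these covectors vanish.

We cover the remaining polygons by countably many manifolds $Y$ over which $T_z$ is a vector bundle. In each case we show that the linear map $g\mapsto d(Rg)|_{T_z}$, on functions flat on $\Delta$, has rank greater than $\dim Y$. Parametric transversality then completes the proof.

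Polygons with one vertex on a curve of $\Delta$ form families of dimension $m$. Two other vertices lie outside $\Delta$, so by (2.3) the rank is $\dim T_z=2m-2>m$.

Polygons with two vertices in $\Delta$ form families of dimension at most one, by (d). They have a third vertex $x_l\notin\Delta$, so the rank is at least $\dim dx_l(T_z)$. If only one of the two covectors is nonzero, this is at least $m-1$. If both are nonzero, (d) shows that one of them is not a multiple of $\omega$, and by (2.3) it does not vanish on $V_l$. Hence
$$\dim dx_l(T_z)\ge(2m-3)-(m-2)=m-1>1.\qquad\square$$

**Proposition 9.** *There is a smooth function $f$ on $S^m$ for which $Rf$ has exactly $2m$ critical orbits, with disjoint sets of vertices. Two of them are nondegenerate. Each of the others contains a split point whose reduced function has the form*
$$h=\pm s^2+h_*(w),\qquad (s,w)\in\mathbf R\times\mathbf R^{m-1}, \tag{5.1}$$
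*where $w=0$ is an isolated critical point of $h_*$.*

*Proof.* We start from Proposition 7 and write $\alpha_r=x_r\circ\gamma$. By (2.3) and (a) there are unique smooth conormal fields $a$ along $\alpha_0$ and $b$ along $\alpha_1$ such that
$$dF(\gamma(t))=x_0^*a(t)+x_1^*b(t).$$
By (b), the field $a$ vanishes only at the $t_j$, and $b$ vanishes on $J_0$.

**Step 1. Extending the reduced function along the arc.** Apply Lemma 8 to the fields $b$, extended by zero to the rest of $\Delta$. In tubular coordinates $(t,y)\in J\times\mathbf R^{m-1}$ around $\alpha_1$ put
$$g_1=\chi(|y|)\Big(-\langle b(t),y\rangle+\tfrac12T_t(y,y)\Big).$$
The cutoff $0\le\chi\le1$ equals $1$ near $0$, is supported in $[0,\eta]$, and satisfies $|y|\,|\chi'(|y|)|\le\eta$. A slowly varying function of $\log|y|$ has these properties.

Along $\gamma$ the differential of $F+Rg_1$ is $x_0^*a$. The space $dx_1(V_0)$ is transverse to $\alpha_1'$, so the choice of the quadratic forms $T_t$ prescribes the Hessian along the fiber of $x_0$ arbitrarily. Nondegenerate forms of a given index form a connected set. We may therefore choose $T_t$, vanishing on $J_0$, so that this Hessian is nondegenerate for all $t\in J$.

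We have $dg_1=-\chi b+O(\eta)$. For small $\eta$, Lemma 8 confines the critical points to the translates of any prescribed neighborhood $U$ of $\Gamma$. If $U$ is thin, then $Rg_1=g_1\circ x_1$ on $U$, and on the support of this function $dF\notin E_1$. Thus no new critical points appear. Replace $f$ by $f+g_1$.

**Step 2. A normal form.** Shift the parameter so that $0\in[t_1,t_q]$, and put $\Pi(t)=\prod_j(t-t_j)$. The zeros of $a$ are simple because the $z_j$ are nondegenerate, so $\xi=a/\Pi$ is a nowhere zero conormal field along $\alpha_0$. Apply Lemma 8 again, now to these fields.

By Step 1, in a thin neighborhood $U$ of $\gamma$ the points with $dF\in E_0$ form a graph over a neighborhood of $\alpha_0$. So the reduced function $h$ is defined near the whole of $\alpha_0$, and $dh=\Pi\xi$ along $\alpha_0$. We claim that in suitable coordinates $(t,y,s)\in J\times\mathbf R\times\mathbf R^{m-2}$, with $\alpha_0=\{y=0,\,s=0\}$,
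$$h=\text{const}+\Pi(t)\,y+Q(s), \tag{5.2}$$
where $Q$ is a nondegenerate quadratic form.

Start with coordinates in which $dy=\xi$ along $\alpha_0$. At $t_j$ we have $h_{tt}=0$, $h_{ts}=0$ and $h_{ty}\ne0$. Hence $h_{ss}$ is nondegenerate there, of index $\kappa-\iota-1$ for every $j$. A substitution $y\mapsto y+q_t(s)$, with $q_t$ quadratic, adds $2\Pi(t)q_t$ to $h_{ss}$. In this way we make $h_{ss}$ nondegenerate along all of $\alpha_0$.

The Morse lemma with parameters now gives $h=\text{const}+yA(t,y)+Q(s)$ with $A(t,0)=\Pi(t)$. After changing $t$ so that the zeros of $A$ become the lines $t=t_j$, we have $A=\Pi(t)B(t,y)$ with $B(t,0)=1$. Taking $yB$ as the new $y$ proves (5.2).

**Step 3. Merging.** Choose three smooth functions with values in $[0,1]$:

- $\psi(t)$ is supported in the interior of $J$ and equals $1$ on a neighborhood of $[t_1,t_q]$;
- $\chi(s)$ equals $1$ for $|s|\le\eta/2$, vanishes for $|s|\ge\eta$, and has gradient $O(1/\eta)$;
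- $\beta(y)$ is supported in $|y|\le\eta^3$, equals $1$ exactly at $y=0$, and satisfies $-\eta\le y\beta'(y)\le0$.

Put $\nu=1-\psi\chi\beta$ and
$$\tilde h=\text{const}+y\prod_j(t-\nu t_j)+Q(s).$$
The function $g_0=\tilde h-h$ is supported near $\alpha_0$, and $dg_0$ is a bounded multiple of $dy$ plus $O(\eta)$. By Lemma 8, for small $\eta$ the critical orbits of $R(f+g_0)$, other than the two extreme ones, correspond to critical points of the functions $\tilde h$. We find these points.

For $|s|\ge\eta/2$ we have $\partial_s\tilde h=\nabla Q+O(\eta^2)\ne0$. For $|s|<\eta/2$, the equation $\partial_s\tilde h=0$ forces $s=0$.

Where $\psi(t)\ne1$, the product $\prod(t-\nu t_j)$ is bounded away from zero, because $\nu t_j\in[t_1,t_q]$. Hence $\partial_y\tilde h\ne0$ there.

In the remaining region $\nu=1-\beta(y)$. For $y\ne0$ the functions $T=t/\nu$ and $Y=y\nu^q$ are local coordinates, and $y\prod(t-\nu t_j)=Y\,\Pi(T)$. This has no critical points with $Y\ne0$. For $y=0$ we have $\partial_y\tilde h=t^q$.

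So the origin is the only critical point of $\tilde h$. It corresponds to the split point $\gamma(0)$. Since $m-2\ge1$, splitting one square off $Q$ gives (5.1). The vertex sets are disjoint by (c). $\square$

## 6. Proof of Theorem 1

We begin with (II). Let $p$ be a prime divisor of $n$. By a result of Makeev (see [Ka, §4]), the map $H^{2m-1}(B\mathbf Z_p;\mathbf Z_p)\to H^{2m-1}(W/\mathbf Z_p;\mathbf Z_p)$ is nonzero. By [Ka, Lemma 3], which rests on the category weight of [FH], this implies $\operatorname{cat}(W/D_n)\ge2m$. Hence each of the $\varphi(n)/2$ functions of Proposition 4 has at least $2m$ critical orbits.

To prove (I), take $f$ from Proposition 9. In the billiard $X_{\epsilon f}$ the degenerate critical points may break up under the terms of order $\epsilon^2$, and these terms depend on $k$. We will first separate the trajectories with different $k$, and then correct each of them individually. All changes of $f$ below are made in small disjoint neighborhoods of the critical vertices.

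Let $z$ be one of the split points of Proposition 9. We take the sign $+$ in (5.1); the other case is symmetric. For $x$ near $x_0(z)$ and $\zeta$ in a bounded interval, consider $L_k$ with
$$y_0=x,\qquad\rho_0=\epsilon\zeta,\qquad\rho_r=\epsilon f(y_r)\quad(r\ne0),$$
as a function of $y_1,\dots,y_{n-1}$. At $\epsilon=0$ it has the critical manifold $x_0^{-1}(x)$. This manifold is nondegenerate, because the kernel of (2.2) projects onto $T_xS^m$.

Reduce to it as in Proposition 4, subtract $n$ and divide by $\epsilon$. Since $z$ is split, the implicit function theorem gives, for small $\epsilon\ne0$, a unique critical configuration near $z$. It extends smoothly to $\epsilon=0$:
$$y_r^k=x_r(z(x))+\epsilon\,\delta_r^k(x,\zeta)+O(\epsilon^2).$$
Its critical value is $n+\epsilon\ell_k$, where
$$\ell_k(x,\zeta,\epsilon)=h(x)+\zeta-f(x)+\epsilon\,G_k(x,\zeta,\epsilon) \tag{6.1}$$
and $G_k$ is smooth. The functions $\ell_k$ and $G_k$ depend only on $f$ near the vertices other than $x_0(z)$. If $f$ is replaced near $x_0(z)$ by $\tilde f$, the trajectories of type $k$ near $z$ correspond to the critical points of $\ell_k(x,\tilde f(x),\epsilon)$.

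In the coordinates (5.1), put $e_k(s)=G_k(x,f(x),0)$ at $x=(s,0)$.

**Lemma 10.** *Keeping the properties of Proposition 9, one can arrange that the numbers $e_k'(0)$, $k\in K$, are distinct.*

*Proof.* We add to $f$ a small multiple $\lambda g$ of a function supported near $x_r(z)$, $r\ne0$. We then restore $h$ near the origin by a small correction supported near $x_0(z)$. This preserves Proposition 9. Choose $r=1$ or $r=-1$ so that the vector
$$\dot x_r=\partial_s\,x_r(z(s,0))\big|_{s=0}$$
is nonzero. This is possible because $(x_1,x_{-1})$ is an embedding. We make two perturbations, and evaluate $\delta_r^k$ at $x=x_0(z)$, $\zeta=f(x_0(z))$.

First take $g(x_r)=0$ and $dg(x_r)=\langle\tau_r,\cdot\rangle$. Then $d(g\circ x_r)=\omega\in E_0$ at $z$, so neither $z$ nor the values of $f$ at its vertices change. By (2.1) and (2.2), the components $\mu_i=\langle\delta_i^k,\tau_i\rangle$ satisfy $\mu_0=0$ and
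$$\tfrac14(2\mu_i-\mu_{i+k}-\mu_{i-k})=df(\tau_i)+\big(\text{a linear combination of the values }f(x_j)\big),\qquad i\ne0.$$
Hence $\mu_r$ increases by $4\lambda j(n-j)/n$, where $0<j<n$ and $jk\equiv r\pmod n$. The numbers $j(n-j)$ are different for different $k\in K$. So for a small generic $\lambda$ the vectors $\delta_r^k$ become distinct.

Next take $g$ vanishing together with its differential at $x_r$, and with Hessian $T$. The correction near $x_0(z)$ then has zero 1-jet at the origin, so it does not affect $e_k'(0)$. Differentiating the critical value gives $\partial_\lambda\ell_k=(\partial L_k/\partial\rho_r)\,g(y_r^k)$. The coefficient of $\epsilon$ in this identity is
$$\partial_\lambda G_k(x,\zeta,0)=dg(\delta_r^k)+c_k\,g,$$
where $c_k$ is a smooth function and $g$, $dg$ are taken at $x_r(z(x))$. Therefore $\partial_\lambda e_k'(0)=T(\delta_r^k,\dot x_r)$. For generic $T$ these numbers are distinct, and a small generic $\lambda$ completes the proof. $\square$

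Now we stretch the critical point into a segment. Let $\phi(s)=\sigma^2\phi_1(s/\sigma)$, where $\phi_1$ is smooth, vanishes on $[-1,1]$, equals $s^2$ for $|s|\ge2$, and satisfies $s\phi_1'(s)>0$ for $|s|>1$. Add to $f$ the function $\phi(s)-s^2$, multiplied by a fixed cutoff in $w$. Its $C^1$-norm is $O(\sigma)$. For small $\sigma$ the critical set of the reduced function is therefore the segment $I=[-\sigma,\sigma]\times\{0\}$, and near $I$
$$h=\phi(s)+h_*(w).$$
We define $e_k$ using the new $f$. The numbers $e_k'(0)$ are unchanged.

Fix a large $M$. On $[-2\sigma,2\sigma]$ the function $2Ms+e_k'(s)$ is increasing and has a single zero $s_k\in(-\sigma,\sigma)$. The points $s_k$ are distinct, since $2Ms_k\to-e_k'(0)$ as $M\to\infty$.

By the implicit function theorem, the equation
$$b_k+G_k(x,\,f+\epsilon b_k,\,\epsilon)=Ms^2+e_k(s)$$
has a smooth solution $b_k(x,\epsilon)$ for $x$ near $I$ and small $\epsilon$. It satisfies $b_k=Ms^2$ when $w=0$ and $\epsilon=0$. Choose cutoffs $\chi_k\ge0$ supported near $I$, with $\sum\chi_k=1$ near $I$ and $\chi_k=1$ near $(s_k,0)$. Put
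$$f_\epsilon=f+\epsilon\sum_k\chi_kb_k .$$
By (6.1), near $I$ we have
$$\ell_k(x,f_\epsilon(x),\epsilon)=\phi(s)+h_*(w)+\epsilon\,\Psi_k(s,w,\epsilon). \tag{6.2}$$
Here $\Psi_k(s,0,0)=Ms^2+e_k(s)$. Moreover, $\Psi_k$ equals $Ms^2+e_k(s)$ identically on a neighborhood of $(s_k,0)$ which does not depend on $\epsilon$.

Let $\epsilon>0$ be small. In that neighborhood the function (6.2) has exactly one critical point, namely $(s_k,0)$. Near any other point of $I$, the derivative $\partial_s\Psi_k$ is nonzero, and $\phi'$ either vanishes or has the same sign. So (6.2) has exactly one critical point near $I$, for every $k\in K$.

Make this construction at all $2m-2$ split points, and let $X=X_{\epsilon f_\epsilon}$. By Proposition 4, the critical points of $\Phi_k^{\epsilon f_\epsilon}$ approach the critical set of $Rf$ as $\epsilon\to0$. Modulo $D_n$, this set consists of two nondegenerate points and $2m-2$ segments, and each of them yields exactly one critical orbit. Thus $X$ has exactly $2m\,|K|=m\varphi(n)$ trajectories of minimal period $n$. As $\epsilon\to0$ it tends to $S^m$ in $C^\infty$, so it is strictly convex for small $\epsilon$. $\square$

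## 7. Proof of Theorem 3

Take $n=p$. Let $M(d)$ be the least number of critical orbits of a Morse function $Rf$ with $f\in C^\infty(S^{d-1})$, and put $M(1)=0$. We claim that
$$M(a+b)\le M(a)+M(b)+2(a+b). \tag{7.1}$$
Splitting $d$ into nearly equal parts then gives $M(d)\le2d\lceil\log_2d\rceil$, and Theorem 3 follows from Proposition 4 with $d=m+1$.

Write $x=(x',x'')\in\mathbf R^a\oplus\mathbf R^b$. The function $R(|x''|^2)$ is a multiple of the trace, on the plane of the polygon, of the projection to $\mathbf R^b$. It is nondegenerate in the sense of Bott. Its critical manifolds are the polygons in $\mathbf R^a$, the polygons in $\mathbf R^b$, and the manifold $B$ of polygons with vertices
$$x_r=e'\cos\Big(\theta+\frac{2\pi r}n\Big)+e''\sin\Big(\theta+\frac{2\pi r}n\Big),\qquad e'\in S^{a-1},\ e''\in S^{b-1}.$$
Suppose that $Rg$ restricts to a Morse function on each of them. Then for small $\delta$ the function $R(|x''|^2+\delta g)$ is Morse, and its critical points correspond to those of the restrictions. Choose $g$ to be optimal on $S^{a-1}$ and on $S^{b-1}$.

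By changing $g$ away from these two spheres we can add to $Rg|_B$ any smooth function $\Psi$ on $B/D_n$. Indeed, every point $x$ outside them is a vertex of exactly one $D_n$-orbit $\varpi(x)$ of polygons in $B$, and $\varpi$ is smooth. Every polygon in $B$ has such a vertex. So there is a function $\chi\ge0$, supported away from the two spheres, with $R\chi>0$ on $B$. The function $\chi\cdot\big((\Psi/R\chi)\circ\varpi\big)$ gives the required change.

Finally, $\cos2n\theta$ is a Bott function on $B/D_n$ with two critical manifolds. Its maximum set consists of the polygons with a vertex in $S^{a-1}$ and is diffeomorphic to $S^{a-1}\times\mathbf{RP}^{b-1}$. Similarly, its minimum set is diffeomorphic to $\mathbf{RP}^{a-1}\times S^{b-1}$. Hence $B/D_n$ carries a Morse function with $2b+2a$ critical points. This proves (7.1). $\square$

## References

[Ba] I. K. Babenko, *Periodic trajectories in three-dimensional Birkhoff billiards*, Math. USSR-Sb. 71 (1992), 1–13.

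[Bi] G. D. Birkhoff, *On the periodic motions of dynamical systems*, Acta Math. 50 (1927), 359–379.

[BHTZ] P. Blagojević, M. Harrison, S. Tabachnikov, G. M. Ziegler, *Counting periodic trajectories of Finsler billiards*, SIGMA 16 (2020), 022.

[D] F. Duzhin, *On the lower bounds for the number of periodic billiard trajectories in manifolds embedded in Euclidean space*, arXiv:math/0112178.

[FH] E. Fadell, S. Husseini, *Category weight and Steenrod operations*, Bol. Soc. Mat. Mexicana 37 (1992), 151–161.

[F] M. Farber, *Topology of billiard problems, II*, Duke Math. J. 115 (2002), 587–621.

[FT] M. Farber, S. Tabachnikov, *Topology of cyclic configuration spaces and periodic trajectories of multi-dimensional billiards*, Topology 41 (2002), 553–589.

[Ka] R. N. Karasev, *Periodic billiard trajectories in smooth convex bodies*, Geom. Funct. Anal. 19 (2009), 423–428; arXiv:0905.1761.

[Ku] N. H. Kuiper, *Double normals of convex bodies*, Israel J. Math. 2 (1964), 71–80.

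[Tab] S. Tabachnikov, *On three-periodic trajectories of multi-dimensional dual billiards*, Algebr. Geom. Topol. 3 (2003), 993–1004.

[Tak] F. Takens, *The minimal number of critical points of a function on a compact manifold and the Lusternik–Schnirelman category*, Invent. Math. 6 (1968), 197–244.
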